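\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Unique factorization for factors of finite rank]
{Some unique factorization results\\ for type $\mathrm{II}_1$ factors of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathfrak F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\hh}{{\mathcal H}}
\newcommand{\ov}{\mathbin{\overline{\otimes}}}
\newcommand{\wc}{\subset_w}
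\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\begin{abstract}
We prove that a full type $\mathrm{II}_1$ factor satisfying a finiteness condition factors uniquely into ``ideal primes'', which determine it up to amplification. The condition holds for every full subfactor of $L^\infty(X)\rtimes\G$, for any probability measure preserving action of any finitely generated linear group $\G$. In particular, among such factors, each of $N\ov M\cong N\ov M'$ and $M^{\ov k}\cong M'^{\ov k}$ implies $M'\cong M^t$ for some $t>0$. When $\G$ is Zariski dense in an adjoint simple algebraic group, we show that $L^\infty(X)\rtimes\G$ is prime for every ergodic action, and that tensor products of the full ones have unique prime factorization.
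\end{abstract}
\maketitle

\section{Introduction}
Ozawa and Popa proved in \cite{OP1} that a tensor product of type $\mathrm{II}_1$ factors of hyperbolic groups splits only in the obvious ways. Their theorem has been extended to many other families, for instance in \cite{Pe,HI,Is,DHI,Dr,IM} and very recently in \cite{Ch}. These results start from a concrete description of the factor, usually one with some negative curvature behind it. For a general full factor, Isono and Marrakchi \cite{IM} showed that there are only countably many tensor decompositions up to stable conjugacy. Here we prove a factorization theorem for full factors whose only hypothesis is a finiteness condition, as in the Krull--Schmidt theorem. We then verify that condition for all full subfactors of crossed products by finitely generated linear groups. We begin with some notation.

All $\mathrm{II}_1$ factors have separable predual, and $P\prec Q$ is Popa's intertwining relation \cite{Po}. A \emph{tensor factor} of $M$ is a subfactor $A$ with $M=A\ov A^c$, where $A^c=A'\cap M$. A tensor factor is \emph{stably conjugate} to $A$ if it is unitarily conjugate to $A^t$ in a decomposition $M=A^t\ov(A^c)^{1/t}$. Finite dimensional tensor factors count as stably conjugate to $\C1$.

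The \emph{rank} of a full $\mathrm{II}_1$ factor $M$ is the supremum of the integers $m$ for which there are a full $\mathrm{II}_1$ factor $N$ and a decomposition
\[
N\ov M=P_1\ov\cdots\ov P_m\qquad\text{with } P_i\not\prec N\text{ for all } i.
\]
Let $\FF$ be the class of full $\mathrm{II}_1$ factors of finite rank. It is closed under tensor products, amplifications and passing to $\mathrm{II}_1$ tensor factors (Lemma \ref{add}). Full factors that are strongly prime in the sense of \cite{Is}, such as those of non-amenable ICC hyperbolic groups, have rank one.

\begin{thm}\label{ideal}
There are a set $\mathfrak P$, whose elements we call ideal primes, and a map $\Div$ from $\FF$ to the non-zero elements of the free commutative monoid on $\mathfrak P$, such that for all $M,M'\in\FF$:
\begin{enumerate}
\item $\Div(M\ov M')=\Div M+\Div M'$;
\item $\Div M=\Div M'$ if and only if $M'\cong M^t$ for some $t>0$;
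\item $\Div M<\Div M'$ if and only if $M'\cong M\ov N$ for some $\mathrm{II}_1$ factor $N$.
\end{enumerate}
\end{thm}

The next theorem describes the position of the tensor factors. The divisor $\Div M$ has one term for each point of the set $\Sp(M)$ appearing in it.

\begin{thm}\label{position}
To each $M\in\FF$ is canonically attached a set $\Sp(M)$ with at most $\rank M$ points, and to each tensor factor $A$ of $M$ a subset $\Sp(A)$, so that $\Sp(A^c)=\Sp(M)\setminus\Sp(A)$. For tensor factors $A,C$ one has $A\prec C$ if and only if $\Sp(A)\subset\Sp(C)$, and $A,C$ are stably conjugate if and only if $\Sp(A)=\Sp(C)$.
\end{thm}

Let $\CC$ be the class of subgroups of finite products $\G_1\times\cdots\times\G_s$, where each $\G_i$ is a finitely generated linear group over some field, or a discrete subgroup of $\GL_n(k)$ for some local field $k$ (archimedean or not).

\begin{thm}\label{finite}
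For every $\G\in\CC$ there is $r<\infty$ with the following property. For any trace preserving action of $\G$ on an amenable tracial von Neumann algebra $D$, every full $\mathrm{II}_1$ subfactor of $D\rtimes\G$ has rank at most $r$. If $\G$ is discrete in $\GL_n(k)$, one can take $r=n-1$.
\end{thm}

Thus the following two corollaries apply to arbitrary full subfactors of $\LL\F_2\ov\cdots\ov\LL\F_2$, of $\LL\,\mathrm{SL}_n(\Z)$, or of $L^\infty(X)\rtimes\mathrm{SL}_3(\Z[t])$. As far as we know they are new in each of these cases.

\begin{cor}\label{cancel}
Let $M,M',N\in\FF$. If $N\ov M\cong N\ov M'$, or if $M^{\ov k}\cong M'^{\ov k}$ for some $k\ge1$, then $M'\cong M^t$ for some $t>0$.
\end{cor}

\begin{cor}\label{count}
Every $M\in\FF$ is a finite tensor product of prime factors, and has at most $2^{\rank M}$ tensor factors up to stable conjugacy. If $M,N\in\FF$ have trivial fundamental groups, then so does $M\ov N$.
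\end{cor}

Neither hypothesis can be dropped. The hyperfinite factor does not cancel. Nor does $\LL\G$ for an ICC group $\G\cong\G\times\G$, and such a group can have property (T) \cite{square}.

Theorem \ref{ideal} says that the classes of factors in $\FF$ up to amplification, together with $\C$, form a Krull monoid. Modules with semilocal endomorphism ring behave in the same way under direct sums \cite{Fa}. We do not know whether every ideal prime is the divisor of a factor. Therefore we do \emph{not} claim that the factorization into prime $\mathrm{II}_1$ factors is unique for every $M\in\FF$. For crossed products we can go further.

\begin{thm}\label{normal}
Let $\G$ be a finitely generated linear group with connected Zariski closure, acting in a trace preserving way on an amenable tracial algebra $D$. Assume that $D\rtimes\G=A\ov B$ for $\mathrm{II}_1$ factors $A,B$. Then $\G$ has a normal subgroup $\Sigma$ such that $B$ is amenable relative to $D\rtimes\Sigma$ and $A$ is amenable relative to $D\rtimes C_\G(\Sigma)$.
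\end{thm}

\begin{cor}\label{prime}
Let $\G$ be a finitely generated Zariski dense subgroup of a connected adjoint simple algebraic group over an algebraically closed field. For every ergodic probability measure preserving action, $M=L^\infty(X)\rtimes\G$ is prime. If the action is strongly ergodic, then $M\in\FF$ and $\Div M$ is a single ideal prime.

If $M_1,\dots,M_n$ are factors of the latter kind and $N\in\FF$ or $N=\C$, then every tensor factor of $N\ov M_1\ov\cdots\ov M_n$ is stably conjugate to $N_1\ov\overline{\bigotimes}_{i\in I}M_i$, for a tensor factor $N_1$ of $N$ and a set $I\subset\{1,\dots,n\}$.
\end{cor}

This covers $\PSL_n(\Z)$ and $\PSL_n(\Z[t])$ for $n\ge3$, their finitely generated Zariski dense subgroups, and the action of $\mathrm{SL}_3(\Z)$ on $\mathbb T^3$. It is a von Neumann algebra counterpart of Zimmer's indecomposability theorem for orbit equivalence relations \cite{Zi}. For $\PSL_n(\Z)$, even the case where $X$ is a point was recorded as open in \cite{DHI}.

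The proofs go as follows. For Theorem \ref{finite}, we record which ratios of singular values can tend to infinity on the Fourier support of the unitaries of a subalgebra. Adjoining a commuting subalgebra either increases the number of such ratios, or forces that subalgebra to have a relatively amenable corner. This develops Ozawa's solidity argument \cite{Oz1} and the use of flag manifolds in \cite{BIP}. Transcendental entries are handled with valuations, in the spirit of \cite{GHW}. No approximation property is assumed; see \cite{DD} for the role of such assumptions in earlier work.

For Theorems \ref{ideal} and \ref{position}, we show that in a longest decomposition of $N\ov M$ each $P_i$ detects exactly one of $A$ and $A^c$, for every tensor factor $A$ of $M$. The $P_i$ then serve as the points of $\Sp(M)$. Single points are moved by commutators of the flip automorphisms used in \cite{IM}.

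For Theorem \ref{normal}, we apply the comultiplication of \cite{PV} to a largest commuting family, and adjoin the image of $A$ to it. Locating the comultiplied tensor factors is also the strategy of \cite{DHI}. We conclude by a minimality argument modeled on Zimmer's algebraic hull; see \cite{TD} for related arguments with invariant means.

\section{Some Results on Linear Groups}
Subalgebras are unital, and $\wc$ denotes weak containment. For $Q$ in a tracial algebra $\MM$, put $\hh_Q=L^2\langle\MM,e_Q\rangle$. Then $P\prec Q$ means that $\hh_Q$ has a non-zero $P$-central vector. By \cite{Po}, this fails exactly when there are $u_n\in\U(P)$ with $\|E_Q(xu_ny)\|_2\to0$ for all $x,y\in\MM$.

For an $\MM$-bimodule $\KK$, write $P\lessdot\KK$ if some $\MM$-bimodule weakly contained in $\KK$ has a non-zero $P$-central vector. Write $P\lessdot Q$ for $P\lessdot\hh_Q$. We use four standard facts.

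\smallskip\noindent
(F1) Suppose $P\lessdot\KK$, and that the left action on $\KK$ extends to an algebra $\BB\supset\MM$ commuting with the right action. Then $\BB$ has a $P$-central state which is normal on $\MM$: extend the state of the central vector to $\B(\KK)$. Conversely, if a semifinite $\BB\supset\MM$ has such a state $\varphi$, there is a net of positive unit vectors $\xi_i\in L^2\BB$, almost commuting with $P$, with $\langle x\xi_i,\xi_i\rangle\to\varphi(x)$ for $x\in\MM$ (see the proof of \cite[Theorem 2.1]{OP2}). Hence $P\lessdot L^2\BB$.

\smallskip\noindent
(F2) A $P$-central vector $\xi$ has left and right densities $h_\xi,h'_\xi\in L^1(P'\cap\MM)$, given by $\langle x\xi,\xi\rangle=\tau(h_\xi x)$ and $\langle\xi x,\xi\rangle=\tau(h'_\xi x)$. Cutting by spectral projections makes both bounded, and then $\|\xi\otimes_\MM\eta\|^2=\tau(h'_\xi h_\eta)$. Fusion preserves weak containment \cite{AD}. So $P\lessdot\KK$ implies $P\lessdot\KK\otimes_\MM\overline\KK$.

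\smallskip\noindent
(F3) Let $P$ be regular in a factor $\MM$. Averaging over the normalizer, we can take $\varphi|_\MM=\tau$ in (F1). Thus $P\lessdot Q$ means that $P$ is amenable relative to $Q$. Likewise, for non-zero $\xi,\eta$ as in (F2), some normalizing unitary $w$ has $\xi\otimes_\MM w\eta w^*\neq0$.

\smallskip\noindent
(F4) Let $\MM=N\rtimes\G$ and let $\sigma$ be a unitary representation of $\G$. Let $\KK(\sigma)$ be $H_\sigma\otimes L^2\MM$, with $au_\gamma(\zeta\otimes x)y=\sigma(\gamma)\zeta\otimes au_\gamma xy$ for $a\in N$. This construction respects weak containment and conjugates, and turns tensor products into fusion. For a $\G$-set $\Omega$, we have $\KK(\ell_2\Omega)=L^2\BB_\Omega$ with $\BB_\Omega=(\ell_\infty\Omega\ov N)\rtimes\G$. Also $\BB_{\G/\Lambda}=\langle\MM,e_{N\rtimes\Lambda}\rangle$.

Define $\Delta\colon\MM\to\MM\ov\LL\G$ by $\Delta(au_\gamma)=au_\gamma\otimes u_\gamma$. For an $\LL\G$-bimodule $\hh$, the restriction of $L^2\MM\otimes\hh$ along $\Delta$ is $\KK(\sigma)$, where $\sigma(\gamma)\zeta=u_\gamma\zeta u_\gamma^*$. The isomorphism is $\zeta\otimes au_g\mapsto au_g\otimes\zeta u_g$.

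\smallskip
A finitely generated linear group need not be discrete in any product of linear groups over local fields. The next lemma replaces discreteness.

\begin{lem}\label{amen}
Let $\G\in\CC$. There are a finite product $G=\prod_v\GL_{n_v}(k_v)$ over local fields, with upper triangular subgroup $\mathsf B$, homomorphisms $\rho_m\colon\G\to G$, and Borel maps $\mu_m\colon G/\mathsf B\to\Prob(\G)$ such that
\[
\lim_m\ \sup_x\|\gamma\mu_m(x)-\mu_m(\rho_m(\gamma)x)\|_1=0\qquad(\gamma\in\G).
\]
\end{lem}
\begin{proof}
The conclusion passes to finite products. It passes to a subgroup $\Lambda$ by pushing forward along a $\Lambda$-equivariant map $\G\to\Lambda$. So we need only treat the two basic kinds of groups. Fix a finite symmetric set $S\ni e$ and $\e>0$. We construct one pair $(\rho,\mu)$ with error $O(\e)$ on $S$, where $G$ does not depend on $(S,\e)$.

\emph{Step 1.} Let $k$ be a local field. Give $k^n$ the norm preserved by the standard maximal compact subgroup, and put $G_t=\{g\in\GL_n(k):\|g^{\pm1}\|\le e^t\}$. We claim there is $R=R(k,n,\e)$ such that, for every $t\ge1$, there is a Borel map $\beta$ from the flag manifold of $k^n$ to $\Prob(G_{Rt})$ with
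\[
\|g\beta(x)-\beta(gx)\|\le\e\qquad(g\in G_t).
\]
Let $\nu_1$ be normalized Haar measure on the set of diagonal $a$ with $|\log|a_{ii}||\le R_1t$. Let $\nu_2$ be normalized Haar measure on the set of upper unitriangular $u$ with $|u_{ij}|\le e^{(j-i)R_2t}$. Write a triangular $b\in G_t$ as $a_0u_0$, with $a_0$ diagonal and $u_0$ unitriangular. Then $\|a_0\nu_1-\nu_1\|=O(1/R_1)$. For $a$ in the support of $\nu_1$, left multiplication by $a^{-1}u_0a$ changes each $u_{ij}$ by at most $ne^{(2R_1+2-R_2)t}$ times its bound. So for suitable $R_2\gg R_1\gg1$, independent of $t$, the measure $\nu=\nu_1*\nu_2$ satisfies $\|b\nu-\nu\|\le\e$. Put $\beta(x)=s(x)\nu$, where $s$ is a Borel section with values in the maximal compact subgroup. The claim follows because $s(gx)^{-1}gs(x)$ is triangular and lies in $G_t$.

If $\G$ is discrete in $\GL_n(k)$, we finish by pushing $\beta$ forward along a Borel $\G$-equivariant map $\GL_n(k)\to\G$.

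\emph{Step 2.} Let $\G$ be finitely generated and linear. After restricting scalars, $\G\subset\GL_n(\K)$ with $\K=\K_0(t_1,\dots,t_d)$ and $\K_0$ a prime field. The entries lie in $\Z[t_1,\dots,t_d,1/f]$ or $\F_p[t_1,\dots,t_d,1/f]$, for one polynomial $f\neq0$. Let $V$ be the finite set of valuations given by the non-constant irreducible factors of $f$ and, if $d\ge1$, by the hyperplane at infinity.

Fix $v\in V$, with valuation ring $\mathcal O$. In suitable affine coordinates, $v$ is the order of vanishing along an irreducible polynomial $h$. Embedding the function field of $\{h=0\}$ in a local field $k_v$ gives a point $z\in k_v^d$ at which only the multiples of $h$ vanish. Choose $z_m\to z$ with coordinates algebraically independent over $\K_0$. Evaluation at $z_m$ is an embedding $\sigma_m\colon\K\to k_v$. With $l_m=-\log|h(z_m)|\to\infty$, we have
\[
-l_m^{-1}\log|\sigma_m(a)|\to v(a)\qquad(a\in\K^\times).
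\]
Choose $c>0$ with $\sigma_m(S)\subset G_{cl_m}$ for large $m$, and an integer $R'>(R+1)c$. For $g\in\GL_n(k_v)$ and finite $W\subset\K^n$, let
\[
L(g,W)=\mathcal O\text{-span}\,\{w\in W:\|g^{-1}\sigma_m(w)\|\le1\}.
\]
Fix $J>8nR'/\e$ and finite sets $W_0\subset\cdots\subset W_{J+1}$ with $SW_j\subset W_{j+1}$ and $h^{R'}e_1,\dots,h^{R'}e_n\in W_0$. Fix $m$ so large that $cl_m\ge1$ and
\[
h^{R'}\mathcal O^n\subset L(g,W_j)\subset h^{-R'}\mathcal O^n
\qquad\text{for all $j$ and all } g\in G_{(R+1)cl_m}.
\]
For such $g$, the chain of lattices $L(g,W_j)$ has at most $2nR'$ strict steps. Let $g\in G_{Rcl_m}$, $\gamma\in S$ and $g'=\sigma_m(\gamma)g$. Both $\gamma L(g,W_j)=L(g',\gamma W_j)$ and $L(g',W_j)$ lie between $L(g',W_{j-1})$ and $L(g',W_{j+1})$. So they agree for all but $4nR'$ values of $j$. With $\beta$ from Step 1 for $t=cl_m$, the map
\[
\zeta_v(x)=\frac1J\sum_{j=1}^J\int\delta_{L(g,W_j)}\,d\beta(x)(g)
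\]
is therefore $2\e$-equivariant under $S$. Its values are supported on one finite set of lattices.

\emph{Step 3.} Let $\zeta$ be the product of the $\zeta_v$, $v\in V$. Its values are measures on tuples $L$ of lattices. If $\gamma$ lies in the stabilizer $\G_L$, the coefficients of its characteristic polynomial have no poles on projective space, so they are constant.

Choose a point $z_0$ with $f(z_0)\ne0$, in $\Z^d$ or in $\overline\F_p^d$. Let $\rho_0$ be evaluation at $z_0$. Then $\G_L\cap\ker\rho_0$ consists of unipotent matrices, so it is nilpotent by Kolchin's theorem. In characteristic zero, $\rho_0(\G)$ is discrete in $G^0=\GL_n(\mathbb R)\times\prod_{p\mid f(z_0)}\GL_n(\mathbb Q_p)$. In positive characteristic it is finite, and we let $G^0$ be trivial. In both cases $\G_L$ acts amenably on the flag manifold $Y$ of $G^0$, since its kernel is amenable and its image is discrete (see \cite[Chapter 5]{BO}).

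We combine these maps as in \cite[Proposition 11]{Oz2}. Write each tuple as $L=g_LL_0$, with $L_0$ a chosen representative of its orbit. Choose Borel maps $\eta_{L_0}\colon Y\to\Prob(\G_{L_0})$ that are $\e$-equivariant under the finitely many elements $g_{\gamma L}^{-1}\gamma g_L$, where $\gamma\in S$ and $L$ is in the support of $\zeta$. Then
\[
\mu(x,y)=\sum_L\zeta(x)(L)\,g_L\,\eta_{L_0}(g_L^{-1}y)
\]
has the required property for $G=G^0\times\prod_{v\in V}\GL_n(k_v)$.
\end{proof}

Fix $G$ as above and put $r=\sum_v(n_v-1)$. Exterior powers define a map
\[
\iota\colon G\to\prod_v\prod_{j=1}^{n_v-1}\mathbb P\big(\mathrm{End}\,\textstyle\bigwedge^jk_v^{n_v}\big).
\]
Let $\overline G$ be the closure of its image. It is a compact $G\times G$-space. For a subset $I$ of the $r$ indices $(v,j)$, let $O_I$ be the set of points whose components of rank one are exactly those indexed by $I$. Each $O_I$ is $G\times G$-invariant. The sets $\partial_I=\bigcup_{I'\supsetneq I}O_{I'}$ and $O_I\cup\partial_I$ are closed.

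\begin{lem}\label{orbit}
For each $I$ there are a compact $G$-space $Y$, a second countable locally compact group $\mathsf L$, and Borel maps $y\colon O_I\to Y$, $l\colon O_I\to\mathsf L$, $c\colon G\times Y\to\mathsf L$ and $b\colon Y\times\mathsf L\to G/\mathsf B$ such that
\[
y(g\omega g')=gy(\omega),\quad l(g\omega)=c(g,y(\omega))\,l(\omega),\quad b(gy,c(g,y)l)=g\,b(y,l).
\]
Moreover, $l$ maps compact sets to relatively compact sets.
\end{lem}
\begin{proof}
Cut the coordinates into blocks at the indices in $I$. Let $\mathsf Q,\mathsf Q^-$ be the block upper and lower triangular groups. Put $Y=G/\mathsf Q$, and let $\mathsf L$ be the block diagonal group modulo block scalars. Let $e_I\in O_I$ be the limit of $\iota(a)$, for block scalar $a$ whose successive ratios tend to infinity. It commutes with the block diagonal group. It is fixed by block scalars, by the unipotent radical of $\mathsf Q$ on the left, and by that of $\mathsf Q^-$ on the right.

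The map $l\mapsto le_I$ is injective on $\mathsf L$. Indeed, if a block of size at least two starts at the index $j$, the $j$-th component of $le_I$ is that block of $l$ up to a scalar. The map is proper into $O_I$, since an unbounded ratio of singular values within a block produces a further component of rank one in the limit. By the Cartan decomposition, $O_I=G_c\mathsf Le_IG_c$, where $G_c$ is the standard maximal compact subgroup.

The images and kernels of the rank one components of $\omega$ give points $y(\omega)\in G/\mathsf Q$ and $y'(\omega)\in\mathsf Q^-\backslash G$. With Borel sections $s,s'$ taking values in $G_c$, we can write $\omega=s(y(\omega))\,l(\omega)e_I\,s'(y'(\omega))$ for a unique $l(\omega)\in\mathsf L$. Let $c(g,y)$ be the image in $\mathsf L$ of $s(gy)^{-1}gs(y)\in\mathsf Q$, and let $b(y,l)=s(y)l\mathsf B$. The identities follow from these definitions, and the last assertion follows from properness.
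\end{proof}

Let $N$ be any tracial algebra, $\MM=N\ov\LL\G$ and $\A=N\otimes_{\min}C^*_\lambda\G$. Fix a homomorphism $\rho\colon\G\to G$. A \emph{$\rho$-module} is a Hilbert space $\KK$ with a left action of $\A$ and a commuting normal right action of $\MM$, such that:
\begin{itemize}
\item $\KK\wc L^2\MM$ as $N$-$\MM$ bimodules;
\item $\KK$ carries a spectral measure $F$ on $G/\mathsf B$ which commutes with the left action of $N$ and the right action of $\MM$, and satisfies $u_\gamma F(Z)u_\gamma^*=F(\rho(\gamma)Z)$.
\end{itemize}
Let $\KK^{\rm nor}$ be the largest subspace on which the left action extends normally to $\MM$. It is an $\MM$-bimodule, though it need not be invariant under $F$. Direct sums of $\rho$-modules are $\rho$-modules.

\begin{lem}\label{central}
Let $P_0,\dots,P_r\subset\MM$ be commuting subalgebras, and let $p\neq0$ be a projection commuting with all of them. Then for some $i$ and some $\rho$-module $\KK$, there is a non-zero $P_i$-central vector in $p\KK^{\rm nor}p$.
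\end{lem}
\begin{proof}
Let $C(\overline G)$ act on $L^2\MM=L^2N\otimes\ell_2\G$ by multiplication, through $\iota\circ\rho$. For a unitary $u$, let $\nu_u$ be the spectral measure of the vector $pu$. For a subalgebra $R$, let $\mathfrak M(R)$ be the weak$^*$ closure of $\{\nu_u:u\in\U(R)\}$. Let $d(R)$ be the largest $|I|$ such that some measure in $\mathfrak M(R)$ charges $O_I$. This number increases with $R$ and lies between $0$ and $r$. So for some $i$, the algebras $R=P_0\vee\cdots\vee P_{i-1}$ (or $\C$, if $i=0$) and $P=P_i$ satisfy $d(R)=d(P\vee R)$.

Choose $u_k\in\U(R)$ and $I$ with $|I|=d(R)$, such that $\nu_{u_k}\to\nu$ and $\delta=\nu(O_I)>0$. In a Hilbert space ultrapower $H$ of $L^2\MM$, the vector $\xi=(pu_k)$ is $P$-central. It generates a normal $\MM$-bimodule $H_0\wc L^2\MM$. Let $E$ be the spectral measure of $C(\overline G)$ on $H$. It commutes with both actions of $N$ and is covariant for both actions of $\G$. So $E(O_I)$ commutes with both actions of $\A$.

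For $v\in\U(P)$, the spectral measure $\nu^v$ of $v\xi$ lies in $\mathfrak M(P\vee R)$. Approximating $v$ in $\|\cdot\|_2$ by unitaries of $\A$ shows that $\nu^v(O_I)=\delta$. There is a compact set $C\subset O_I$ with
\begin{equation}\label{tight}
\nu^v(C)\ge\delta/2\qquad(v\in\U(P)).
\end{equation}
Otherwise the $\nu^v$ would give mass at least $\delta/2$ to arbitrarily small neighborhoods of $\partial_I$. A limit of them would charge $\partial_I$, contradicting $d(P\vee R)=|I|$.

Use the notation of Lemma \ref{orbit}. On $\widetilde H=L^2(\mathsf L)\otimes E(O_I)H$, define the unitary
\[
W=\int_{O_I}\lambda_{\mathsf L}(l(\omega))\otimes dE(\omega).
\]
Let $a\in\A$ act on the left by $W(1\otimes a)W^*$, and on the right through the second leg. Then $N$ acts on the left through the second leg, while $u_\gamma$ acts by
\[
(1\otimes u_\gamma)\int\lambda_{\mathsf L}\big(c(\rho(\gamma),y(\omega))\big)\otimes dE(\omega).
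\]
The two actions commute because $y$ is right invariant. Let $F$ be the image, under $(l,\omega)\mapsto b(y(\omega),l)$, of the natural spectral measure on $\mathsf L\times O_I$. It is covariant, and it commutes with $N$ and with the right action.

Choose compact sets $C_0,C_1\subset\mathsf L$ with $|C_0|>0$ and $l(C)C_0\subset C_1$, where $|\cdot|$ is left Haar measure. Define $V,V'\colon H_0\to\widetilde H$ by
\[
V\eta=1_{C_1}\otimes E(O_I)\eta,\qquad V'\eta=W(1_{C_0}\otimes E(O_I)\eta).
\]
Then $V$ is $N$-$\A$ bimodular and $V'$ is left $\A$-modular. By \eqref{tight},
\begin{equation}\label{overlap}
\langle Vv\xi,V'v\xi\rangle=\int_{O_I}|C_1\cap l(\omega)C_0|\,d\nu^v(\omega)\ge|C_0|\delta/2 .
\end{equation}

Let $\KK$ be the closed span of the spaces $u_\gamma F(Z)VH_0$. It is invariant under $F$ and both actions. As an $N$-$\A$ bimodule it is spanned by bounded bimodular images of $H_0$, so it embeds in a multiple of $H_0$. Hence its right action extends normally to $\MM$, and $\KK$ is a $\rho$-module.

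Let $q$ be the projection of $\widetilde H$ onto $\KK^{\rm nor}$. The projection of $V'H_0$ to $\KK$ already lies in $\KK^{\rm nor}$. So $\langle qV\eta,qV'\eta'\rangle=\langle V\eta,V'\eta'\rangle$. By normality, $qV$ is right $\MM$-modular and $qV'$ is left $\MM$-modular. Since $v\xi=\xi v$ and $\xi=p\xi p$, the inequality \eqref{overlap} becomes
\[
\langle v^*(p\,qV\xi)v,\ qV'\xi\rangle\ge|C_0|\delta/2\qquad(v\in\U(P)).
\]
The vector of least norm in the closed convex hull of the vectors $v^*(p\,qV\xi)v$ is the one we want.
\end{proof}

\begin{prop}\label{bound}
Let $\G\in\CC$ act on an amenable tracial algebra $D$, and let $M\subset D\rtimes\G$ be a von Neumann subalgebra. For any tracial $N$ and any commuting subalgebras $P_0,\dots,P_r\subset N\ov M$, there is $i$ with $P_i\lessdot N$.
\end{prop}
\begin{proof}
First let $M=\LL\G$. We claim that for each $\rho$ there are an index $i$, a $\rho$-module $\KK$ and a $P_i$-central vector $\zeta\in\KK^{\rm nor}$ with both densities at most $1$ and $\|\zeta\|^2\ge1/(4r+4)$.

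For each $i$, take a maximal family of non-zero $P_i$-central vectors in normal parts of $\rho$-modules, subject to the left densities and the right densities each having sum at most $1$. Let $\zeta_i$ be its direct sum. Let $q_i,q_i'$ be the spectral projections for $[0,1/2]$ of its two densities, and let $z_i,z_i'$ be their central supports in $P_i'\cap\MM$. The projections $z_i,z_i'$ commute with every $P_j$, and have trace at least $1-2\|\zeta_i\|^2$. If the claim fails, then $p=\bigwedge_i(z_i\wedge z_i')\neq0$. Lemma \ref{central} gives a non-zero $P_i$-central vector $\eta=p\eta p$ for some $i$. There are $w,w'\in\U(P_i'\cap\MM)$ with $q_iw\eta w'q_i'\neq0$. After cutting and rescaling, this vector can be added to the family. This contradicts maximality and proves the claim.

Apply the claim to the homomorphisms $\rho_m$ of Lemma \ref{amen}. After passing to a subsequence, we obtain vectors $\zeta_m\in\KK_m^{\rm nor}$ that are central for a fixed $P=P_i$. Let $f_{m,g}$ be the operator on $\KK_m$ given by the function $x\mapsto\mu_m(x)(g)^{1/2}$. Define an isometry
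\[
T_m\colon\KK_m\to\ell_2\G\otimes\KK_m,\qquad T_m\eta=\sum_g\delta_g\otimes u_g^*f_{m,g}\eta .
\]
On the target, let $\G$ act on the left by $\lambda\otimes1$. Let $N$ act on the left, and $\MM$ on the right, through $\KK_m$. With these actions the target is weakly contained in $\ell_2\G\otimes L^2\MM=\hh_N$ as an $\A$-$\MM$ bimodule. The map $T_m$ is $N$-$\MM$ bimodular, and
\[
\|T_mu_\gamma-(\lambda_\gamma\otimes1)T_m\|^2\le\sup_x\|\gamma\mu_m(x)-\mu_m(\rho_m(\gamma)x)\|_1 .
\]
So $\|T_ma-aT_m\|\to0$ for all $a\in\A$.

Extend the vector functional of $T_m\zeta_m$ to a positive functional on $\B(\hh_N)$, and let $\psi$ be a weak$^*$ cluster point of these extensions. Write $x^\circ$ for right multiplication by $x\in\langle\MM,e_N\rangle$. Then $\psi\neq0$, and $\psi(x^\circ)\le\tau(x)$ for $x\in\MM_+$. For $v\in\U(P)$ and $a\in\U(\A)$ we have $\|a\zeta_m-\zeta_mv\|\le\|a-v\|_2$, hence $\psi(|a-v^\circ|^2)\le\|a-v\|_2^2$. Since $a$ commutes with every $x^\circ$, it follows that
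\[
|\psi((v^\circ)^*x^\circ v^\circ)-\psi(x^\circ)|\le2\|x\|\,\|a-v\|_2 .
\]
The right side can be made arbitrarily small. So $x\mapsto\psi(x^\circ)$ is $P$-central on $\langle\MM,e_N\rangle$ and normal on $\MM$. By (F1), $P\lessdot N$.

In general, put $\MM=N\ov(D\rtimes\G)$. The first case gives $\Delta(P_i)\lessdot\MM\otimes1$ for some $i$. By (F4), $P_i\lessdot\KK(\lambda)=\hh_{N\ov D}$. As $D$ is amenable, $\hh_{N\ov D}\wc\hh_N$. Finally, the restriction of $\hh_N$ to $N\ov M$ is contained in a multiple of $L^2N\otimes L^2M\otimes L^2M$. So $P_i\lessdot N$ inside $N\ov M$.
\end{proof}

Now let $\G$ be a countable linear group with connected Zariski closure. Call a subgroup \emph{closed} if it is the intersection of $\G$ with an algebraic group. Call it \emph{connected} if moreover its Zariski closure is connected. Its dimension is that of its Zariski closure. Centralizers are closed. A proper closed subgroup of a connected subgroup has smaller dimension. A closed $\Lambda$ has a connected subgroup $\Lambda^\circ$ of finite index, and $\ell_2(\G/\Lambda)\subset\ell_2(\G/\Lambda^\circ)$.

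\begin{prop}\label{hull}
Let $B$ be a regular subalgebra of a factor $M=D\rtimes\G$. There is a connected normal subgroup $\Sigma_B$ such that:
\begin{enumerate}
\item $B\lessdot D\rtimes\Sigma_B$;
\item $B\lessdot\KK(\ell_2\Omega)$ fails whenever all stabilizers of $\Omega$ are closed of dimension less than $\dim\Sigma_B$;
\item if $\Lambda$ is closed and $B\lessdot D\rtimes\Lambda$, then $\Sigma_B\subset\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal S_d$ be the set of connected subgroups of dimension $d$, and let $\Omega_d=\bigsqcup_{\Sigma\in\mathcal S_d}\G/\Sigma$. Take the least $d$ with $B\lessdot\KK(\ell_2\Omega_d)$, and write $\Omega=\Omega_d$ and $\mathcal S=\mathcal S_d$. Then (2) holds with $d$ in place of $\dim\Sigma_B$. Fix a $B$-central state $\varphi$ on $\BB_\Omega$ with $\varphi|_M=\tau$.

Let $q\colon\Omega\to\mathcal S$ be the stabilizer map, and let $e_\Sigma$ be the indicator of $q^{-1}(\Sigma)$. This embeds $\BB_{\mathcal S}$ in $\BB_\Omega$. Let $\mathcal J$ be the span of the elements $xe_\Sigma y$ with $x,y\in M$. The trace of $\BB_{\mathcal S}$ is given by $\Tr(xe_\Sigma y)=\tau(xy)$. For $T\in\mathcal J$, the element $T^*T$ is a finite sum of terms $y^*e_\Sigma y$. To see this, use $e_\Sigma xe_\Sigma=E(x)e_\Sigma$, where $E$ is the expectation onto $D\rtimes N_\G(\Sigma)$, and factor the resulting positive matrix over that algebra. Since $\varphi(y^*e_\Sigma y)\le\tau(y^*y)$, we get $|\varphi(T)|\le\|T\|_{2,\Tr}$. So there is $h\in L^2\BB_{\mathcal S}$ with $\varphi(T)=\langle T,h\rangle$ on $\mathcal J$.

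We claim that some positive $T\in\mathcal J$ has $\varphi(w^*Tw)>1/2$ for all unitaries $w$ normalizing $B$. By (F1), there are almost $B$-central unit vectors $\xi_i=\sum_x\delta_x\otimes\xi_{i,x}\in\KK(\ell_2\Omega)$ with $\langle a\xi_i,\xi_i\rangle\to\tau(a)$ for $a\in M$. We may take the sums finite and $\xi_{i,x}\in M$. Put $T_i=\sum_x\xi_{i,x}^*e_{q(x)}\xi_{i,x}\in\mathcal J$. If the claim fails, choose normalizing unitaries $w_i$ with $\varphi(w_i^*T_iw_i)\le1/2$.

Embed $\BB_{\Omega\times\Omega}$ in $\B(\ell_2\Omega)\ov\BB_\Omega$, sending $u_\gamma$ to $\lambda_\Omega(\gamma)\otimes u_\gamma$. Regard $\xi_i$ as a column over $M$, and define states on $\BB_{\Omega\times\Omega}$ by
\[
\psi_i(T)=\varphi(w_i^*\xi_i^*T\xi_iw_i).
\]
Every bounded column $\eta$ over $M$ satisfies $\varphi(w_i^*\eta^*\eta w_i)=\|\eta\|_2^2$. As $\varphi(w_i^*\cdot w_i)$ is $B$-central, for $v\in\U(B)$ we get
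\[
|\psi_i(v^*Tv)-\psi_i(T)|\le2\|T\|\,\|v\xi_i-\xi_iv\|_2 .
\]
So a cluster point $\psi$ is $B$-central, and $\psi|_M=\tau$. The invariant set $\{(x,y):q(x)=q(y)\}$ has $\psi_i$-mass $\varphi(w_i^*T_iw_i)\le1/2$. Hence $\psi$ charges its complement. On the complement, each stabilizer is the intersection of two distinct members of $\mathcal S$, and so has dimension less than $d$. By (F1), this contradicts the choice of $d$ and proves the claim.

Let $T_0$ be the vector of least norm in the closed convex hull of the $w^*Tw$ in $L^2\BB_{\mathcal S}$. It is $M$-central because $B$ is regular, and $\langle T_0,h\rangle\ge1/2$. So $T_0$ and $h$ both have a non-zero component over some conjugacy class $\mathcal O\subset\mathcal S$. The function $\Sigma\mapsto\|e_\Sigma T_0\|$ is invariant and square summable, so $\mathcal O$ is finite. Since $\G$ has connected Zariski closure, $\mathcal O$ consists of one normal subgroup $\Sigma_B$. As $h$ has a non-zero component there, $\varphi(e_{\Sigma_B})>0$. This proves (1) and (2).

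In the situation of (3), (F3) gives $B\lessdot\KK(\ell_2(\G/\Sigma_B\times\G/\Lambda))$. By (2), $\dim(\Sigma_B\cap\Lambda)=d$. So $\Sigma_B\subset\Lambda$.
\end{proof}

\section{Some Results on Tensor Factors and Stable Conjugacy}
The next lemma comes from \cite{BMO,IM}. We include the short proof because we need the explicit form of (1).

\begin{lem}\label{gap}
Let $\MM=A\ov B$ be a $\mathrm{II}_1$ factor.
\begin{enumerate}
\item For a finite sum $\zeta=\sum_jx_je_Ay_j\in\hh_A$ and $b\in\U(B)$, put $\zeta_b=\sum_jx_jby_j\in L^2\MM$. Given a finite set $S\subset\MM$ and $\e>0$, there are $w_1,\dots,w_n\in\U(B)$ such that, for all $x,y\in S$ and $b\in\U(B)$,
\[
\Big|\langle x\zeta y,\zeta\rangle-\frac1n\sum_l\langle x\zeta_{w_lb}\,y,\zeta_{w_lb}\rangle\Big|<\e .
\]
In particular $\hh_A\wc L^2\MM$.
\item If $X$ is a full tensor factor of $\MM$ and $X\lessdot A$, then $X\prec A$.
\end{enumerate}
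\end{lem}
\begin{proof}
(1) Choose the $w_l$ so that $\frac1n\sum_lw_l^*zw_l$ is close to $E_A(z)$ in $\|\cdot\|_2$ for the finitely many elements $z=x_i^*xx_j$. Then expand both inner products and use $b^*E_A(z)b=E_A(z)$.

(2) By (1), $\hh_A\wc L^2X$ as $X$-bimodules. By \cite[Theorem 2.1]{Co}, the projection $e$ of $L^2X$ onto $\C1$ lies in $C^*(X,JXJ)$. In any bimodule weakly contained in $L^2X$, it acts as the projection onto the central vectors. It is non-zero on a bimodule weakly contained in $\hh_A$, hence on $\hh_A$ itself.
\end{proof}

Call tensor factors $X,Y$ of a $\mathrm{II}_1$ factor $\MM$ \emph{orthogonal}, and write $X\perp Y$, if $X\prec Y^c$. This relation is symmetric \cite[Lemma 3.5]{Va}. It depends only on the stable conjugacy classes, and it does not change if $\MM$ is replaced by $N\ov\MM$. We have $X\perp X$ only if $X$ is finite dimensional. We also need the following.

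\smallskip\noindent
(O1) If $X\prec Y$, then after stable conjugacy $X\subset Y$, by \cite[Proposition 12]{OP1}. In that case $Y=X\ov(X'\cap Y)$, by \cite{GK}.

\smallskip\noindent
(O2) If $Y_1,Y_2$ commute and $X$ is orthogonal to both, then $X\perp Y_1\vee Y_2$. Indeed $\hh_{Y_1^c}\otimes_\MM\hh_{Y_2^c}=\hh_{(Y_1\vee Y_2)^c}$, and (F3) applies.

\smallskip
By (O1), (O2) and induction, finitely many pairwise orthogonal tensor factors can be made to commute by stable conjugacies. Call a family of pairwise orthogonal tensor factors of $N\ov M$, none of which is orthogonal to $M$, a \emph{system} for $M$ with coefficient $N$. Then $\rank M$ is the supremum of the sizes of the systems with full coefficient. Recall that tensor products and tensor factors of full factors are full \cite{Co}.

For $M\in\FF$, let the \emph{length} $\ell(M)$ be the largest size of a system with coefficient in $\FF$. A system of this size with coefficient in $\FF$ is a \emph{frame}. We have $1\le\ell(M)\le\rank M$. Finite dimensional factors are given rank and length $0$.

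\begin{lem}\label{add}
The rank is invariant under amplification and additive under tensor products. On $\FF$, the same holds for the length.
\end{lem}
\begin{proof}
Invariance follows from $N\ov M=N^{1/t}\ov M^t$. The union of systems for $A$ and $B$, with coefficients $N_1$ and $N_2$, is a system for $A\ov B$ with coefficient $N_1\ov N_2$. Conversely, take a system for $A\ov B$ with coefficient $N$. By (O2), no member is orthogonal to both $A$ and $B$. The members not orthogonal to $A$ form a system for $A$ with coefficient $N\ov B$, and similarly for $B$. So the rank is additive, and $\FF$ has the closure properties stated in the introduction. The same argument now applies to the length.
\end{proof}

\begin{prop}\label{frame}
Let $F$ be a frame of $M\in\FF$. For a tensor factor $A$ of $M$, put $S_F(A)=\{X\in F:X\not\perp A\}$. Then $|S_F(A)|=\ell(A)$ and $S_F(A^c)=F\setminus S_F(A)$. For tensor factors $A,C$ of $M$,
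\[
A\perp C\iff S_F(A)\cap S_F(C)=\emptyset,\qquad A\prec C\iff S_F(A)\subset S_F(C).
\]
Moreover, $S_F(A)=S_F(C)$ if and only if $A$ and $C$ are stably conjugate.
\end{prop}
\begin{proof}
The sets $S_F(A)$ and $S_F(A^c)$ cover $F$. They have at most $\ell(A)$ and $\ell(A^c)$ elements, while $|F|=\ell(A)+\ell(A^c)$. This proves the first two assertions. In particular, $S_F(A)$ is a frame of $A$.

If $A\prec C^c$, then $S_F(A)\subset S_F(C^c)$ by (O1). Conversely, suppose $S_F(A)\cap S_F(C)=\emptyset$. Then $C$ is orthogonal to every member of the frame $S_F(A)$. A frame cannot be enlarged, so $C\perp A$. The second equivalence is the first applied to $C^c$.

If $S_F(A)=S_F(C)$, then $C=A\ov Z$ after stable conjugacy, with $\ell(Z)=0$. So $Z$ is finite dimensional. The converse is clear.
\end{proof}

We now remove the dependence on the frame. Two frames $F,F'$ of $M$, with coefficients $N,N'$, can be compared inside $N\ov N'\ov M$. Let $S$ be the map of Proposition \ref{frame} for some frame of this larger factor. The sets $S(X)$, $X\in F$, are disjoint and lie in $S(N)\cup S(M)$. Each meets $S(M)$, which has $|F|$ points, so each meets it in exactly one point. The same holds for $F'$, with $N'$ in place of $N$. Thus $X\in F$ and $X'\in F'$ are non-orthogonal exactly when they determine the same point of $S(M)$. Non-orthogonality is therefore a bijection $F\to F'$, and it carries $S_F(A)$ to $S_{F'}(A)$. The same description with three coefficients shows that these bijections are compatible with composition.

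We use them to identify all frames of $M$ with one finite set $\Sp(M)$, and we write $\Sp(A)$ for the subset $S_F(A)$. Isomorphisms carry frames to frames, so they induce bijections of these sets, functorially. Taking unions of frames gives a canonical identification
\[
\Sp(A\ov B)=\Sp(A)\sqcup\Sp(B),
\]
consistent with the notation for subsets. It is compatible with tensor products of isomorphisms and with permutations of tensor factors.

Call $p\in\Sp(M)$ and $q\in\Sp(M')$ \emph{equivalent} if there are $N,N'\in\FF$ and an isomorphism $N\ov M\to N'\ov M'$ carrying $p$ to $q$. Tensoring with identity maps and composing shows that this is an equivalence relation. The ideal primes are its classes.

\begin{prop}\label{swap}
Let $p\in\Sp(M)$ and $q\in\Sp(M')$ be equivalent. There are $L\in\FF$ and an automorphism of $L\ov M\ov M'$ which exchanges $p$ and $q$, and fixes all other points of $\Sp(M)\sqcup\Sp(M')$.
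\end{prop}
\begin{proof}
Take $N,N'$ as in the definition, and let $N''$ be the coefficient of a frame of $M$. Put $\MM=N\ov M\ov N'\ov M'\ov N''$. The given isomorphism and its inverse define an automorphism $\alpha$ of $\MM$ with $\alpha(p)=q$. The members of the frame are tensor factors of $\MM$. As above, one of them, $X$, satisfies $\Sp(X)\cap\Sp(M)=\{p\}$.

We have $\Sp(\MM^{\ov3})=\Sp(\MM)\times\{1,2,3\}$. Let $\theta$ be the automorphism exchanging the first and second copies of $M$. Let $\theta'$ exchange the second and third copies of $X$. On the fiber over $x\in\Sp(\MM)$, the map $\theta$ acts by $(1\,2)$ if $x\in\Sp(M)$, and trivially otherwise. Likewise $\theta'$ acts by $(2\,3)$ if $x\in\Sp(X)$, and trivially otherwise. So their commutator induces a $3$-cycle on $(p,1),(p,2),(p,3)$ and fixes everything else. Its conjugate by $\alpha\otimes\mathrm{id}\otimes\mathrm{id}$ induces a $3$-cycle on $(q,1),(p,2),(p,3)$.

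These two cycles generate the alternating group on the four points. So some automorphism exchanges $(p,1)$ with $(q,1)$, exchanges $(p,2)$ with $(p,3)$, and fixes the rest. Take for $L$ the relative commutant of the first copy of $M\ov M'$.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorems \ref{ideal} and \ref{position}]
Theorem \ref{position} is Proposition \ref{frame} together with the construction following it. For Theorem \ref{ideal}, let $\Div M$ be the sum of the classes of the points of $\Sp(M)$. It is additive and invariant under isomorphism. In $N\ov M=N^{1/t}\ov M^t$, the tensor factors $M$ and $M^t$ define the same subset. So $\Div M^t=\Div M$. This gives (1) and the ``if'' parts of (2) and (3).

Suppose $\Div M\le\Div M'$. Match the points $p$ of $\Sp(M)$ injectively with equivalent points $q_p$ of $\Sp(M')$. Apply Proposition \ref{swap} to each pair, with its own factor $L_p$. Composing the resulting automorphisms gives an automorphism $\beta$ of $(\overline{\bigotimes}_pL_p)\ov M\ov M'$ with $\Sp(\beta(M))\subset\Sp(M')$. Hence $\beta(M)\prec M'$. By (O1), $M'^{\,t}\cong M\ov Z$ for some $t>0$ and some factor $Z$. Comparing lengths shows that $Z$ is finite dimensional if $\Div M=\Div M'$, and of type $\mathrm{II}_1$ otherwise.
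\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $M\subset D\rtimes\G$ and $N$ be full, and suppose $N\ov M=P_1\ov\cdots\ov P_m$ with $m>r$. By Proposition \ref{bound}, $P_i\lessdot N$ for some $i$. By Lemma \ref{gap}(2), $P_i\prec N$. If $\G$ is discrete in $\GL_n(k)$, then Lemma \ref{amen} holds with $G=\GL_n(k)$, so $r=n-1$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cancel} and \ref{count}]
A free commutative monoid has cancellation and unique roots, which gives Corollary \ref{cancel}. The first sentence of Corollary \ref{count} follows from Lemma \ref{add} and Theorem \ref{position}.

An element $t$ of the fundamental group of $M\ov N$ is the module of an automorphism $\theta$ of $M^\infty\ov N^\infty$, where $M^\infty=M\ov\B(\ell_2)$. This automorphism permutes the finitely many stable conjugacy classes of tensor factors. So some power $\theta^k$ preserves the class of $M$. Up to an inner automorphism, $\theta^k$ is then a tensor product of automorphisms of $M^\infty$ and $N^\infty$. If both fundamental groups are trivial, then $t^k=1$.
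\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Put $M=D\rtimes\G$. Take $\Sigma_B$ from Proposition \ref{hull}, and put $C=C_\G(\Sigma_B)$. For a tracial algebra $N$, write $\MM=N\ov M=(N\ov D)\rtimes\G$, and regard $\Delta$ as a map from $\MM$ into $\MM\ov M=(\MM\ov A)\ov B$. We first show that every subalgebra $P\subset\MM$ satisfies
\begin{equation}\label{key}
\Delta(P)\lessdot\MM\ov A\quad\Longrightarrow\quad P\lessdot N\ov(D\rtimes C).
\end{equation}

Let $\sigma$ be the conjugation representation of $\G$ on $\hh_A=L^2\langle M,e_A\rangle$. It is self-conjugate. By (F4), the hypothesis of \eqref{key} gives $P\lessdot\KK(\sigma)$. By (F2), $P\lessdot\KK(\sigma^{\otimes k})$ whenever $k$ is a power of $2$.

The conjugation representation on $L^2M$ is $\pi\otimes\ell_2\G$, where $\pi$ is the representation on $L^2D$ and $\G$ acts on itself by conjugation. By Lemma \ref{gap}(1), $\sigma\wc\pi\otimes\ell_2\G$. So for every connected subgroup $\Sigma$,
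\begin{equation}\label{descent}
\ell_2(\G/\Sigma)\otimes\sigma\ \wc\ \pi\otimes\bigoplus_g\ell_2\big(\G/C_\Sigma(g)^\circ\big),
\end{equation}
where $g$ runs over $\G$.

Suppose $\Sigma\not\subset C$. Then $\Lambda=C_\G(\Sigma)$ does not contain $\Sigma_B$, so $B\not\prec D\rtimes\Lambda$ by Proposition \ref{hull}(3). Choose $b_n\in\U(B)$ with $\|E_{D\rtimes\Lambda}(xb_ny)\|_2\to0$ for all $x,y\in M$. Taking $b=b_n$ in Lemma \ref{gap}(1) gives $\sigma\wc\pi\otimes\ell_2(\G\setminus\Lambda)$ as representations of $\Sigma$. Inducing to $\G$, we see that in \eqref{descent} we may restrict to $g\notin\Lambda$. For such $g$, $\dim C_\Sigma(g)<\dim\Sigma$.

Start with $\Sigma=\G$ and iterate. At each step, a subgroup not contained in $C$ is replaced by subgroups of smaller dimension, while subgroups of $C$ stay in $C$. Thus, for $k\ge\dim\G$,
\[
\sigma^{\otimes k}\wc\pi^{\otimes k}\otimes\ell_2\Omega,
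\]
where $\Omega$ is a union of sets $\G/\Sigma$ with $\Sigma\subset C$. The set $\Omega$ maps equivariantly to $\G/C$. So the left action on $\KK(\pi^{\otimes k}\otimes\ell_2\Omega)$ extends to $\BB_{\G/C}$, commuting with the right action. Now (F1) proves \eqref{key}.

Let $m\ge0$ be the largest integer for which there are a tracial $N$ and commuting subalgebras $P_1,\dots,P_m\subset N\ov B$, none of which satisfies $P_i\lessdot N$. It exists by Proposition \ref{bound}. Fix such a family. The $m+1$ algebras
\[
\Delta(P_1),\dots,\Delta(P_m),\ \Delta(1\otimes A)\ \subset\ (\MM\ov A)\ov B
\]
commute. By maximality, applied with the coefficient algebra $\MM\ov A$, one of them satisfies the hypothesis of \eqref{key}.

Suppose it is $\Delta(P_i)$, so that $P_i\lessdot\KK(\ell_2(\G/C))$. Since $B$ is amenable relative to $D\rtimes\Sigma_B$, some $\MM$-bimodule weakly contained in $\KK(\ell_2(\G/\Sigma_B))$ has an $N\ov B$-central vector with both densities equal to $1$. Fusion with this vector gives
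\[
P_i\lessdot\KK\big(\ell_2(\G/C\times\G/\Sigma_B)\big).
\]
All stabilizers here equal the abelian group $C\cap\Sigma_B$. So this bimodule is weakly contained in $\KK(\lambda)=\hh_{N\ov D}$, and hence in $\hh_N$. Restricting to $N\ov B$ gives $P_i\lessdot N$, contrary to the choice of $P_i$.

Therefore $\Delta(1\otimes A)\lessdot\MM\ov A$, and \eqref{key} gives $A\lessdot D\rtimes C$. By (F3), the theorem holds with $\Sigma=\Sigma_B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{prime}]
The group $\G$ is ICC, so $M$ is a factor. Every non-trivial normal subgroup of $\G$ is Zariski dense and has trivial centralizer. Also, $\G$ is non-amenable by the Tits alternative. So Proposition \ref{hull}, with $D=\C$ and $B=\LL\G$, gives $\Sigma_B=\G$. Part (2) of that proposition then shows that conjugation on $\ell_2(\G\setminus\{e\})$ has no almost invariant vectors.

Apply this to the norms of the Fourier coefficients of a central sequence, as in \cite{Cho}. We obtain $M'\cap M^\omega\subset L^\infty(X)^\omega$. So $M$ is not McDuff, and it is full if the action is strongly ergodic. If $M=A\ov B$ with $A,B$ of type $\mathrm{II}_1$, then one of the two subgroups in Theorem \ref{normal} is trivial. So $A$ or $B$ is amenable, and $M$ is McDuff by \cite{Co}. Hence $M$ is prime.

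Now let the action be strongly ergodic. Then $M\in\FF$ by Theorem \ref{finite}. Apply Theorem \ref{normal} to $\G\times\G$ and a decomposition $M\ov M=A\ov B$. There is $I\subset\{1,2\}$ such that the centralizer of $\Sigma$ is the subproduct $\G_I$, and $\Sigma\subset\G_{I^c}$. Since $L^\infty(X)$ is amenable, $A\lessdot M_I$ and $B\lessdot M_{I^c}$, for the corresponding subproducts of $M\ov M$. By Lemma \ref{gap}(2) and Theorem \ref{position}, $\Sp(A)=\Sp(M_I)$.

Suppose $\ell(M)\ge2$. Apply Proposition \ref{swap} to a point of $\Sp(M\otimes1)$ and its copy in $\Sp(1\otimes M)$. The image of $M\otimes1$ then defines a subset of $\Sp(M\ov M)$ which meets both halves and contains neither. By (O1), this image is stably conjugate to a tensor factor of $M\ov M$. This contradicts the previous paragraph. So $\ell(M)=1$.

Finally, let $A$ be a tensor factor of $N\ov M_1\ov\cdots\ov M_n$. Let $I$ be the set of $i$ for which the single point of $\Sp(M_i)$ lies in $\Sp(A)$, and put $M_I=\overline{\bigotimes}_{i\in I}M_i$. By Theorem \ref{position} and (O1), $A=M_I\ov Z$ after stable conjugacy, with $\Sp(Z)\subset\Sp(N)$. So $Z$ is stably conjugate to a tensor factor $N_1$ of $N$. Then $\Sp(A)=\Sp(N_1\ov M_I)$, and Theorem \ref{position} completes the proof.
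\end{proof}

\begin{thebibliography}{GHW}
\bibitem[AD]{AD} C. Anantharaman-Delaroche, \emph{Amenable correspondences and approximation properties for von Neumann algebras}, Pacific J. Math. 171 (1995).
\bibitem[BMO]{BMO} J. Bannon, A. Marrakchi and N. Ozawa, \emph{Full factors and co-amenable inclusions}, Comm. Math. Phys. 378 (2020).
\bibitem[BIP]{BIP} R. Boutonnet, A. Ioana and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem[BO]{BO} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem[Ch]{Ch} I. Chifan, \emph{Primeness for von Neumann algebras arising from negatively curved groups}, arXiv:2612.21612.
\bibitem[Cho]{Cho} M. Choda, \emph{Inner amenability and fullness}, Proc. Amer. Math. Soc. 86 (1982).
\bibitem[Co]{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
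\bibitem[DD]{DD} C. Ding and D. Drimbe, \emph{Relative solidity for biexact groups in measure equivalence}, arXiv:2503.24167.
\bibitem[Dr]{Dr} D. Drimbe, \emph{Prime $\mathrm{II}_1$ factors arising from actions of product groups}, J. Funct. Anal. 278 (2020).
\bibitem[DHI]{DHI} D. Drimbe, D. Hoff and A. Ioana, \emph{Prime $\mathrm{II}_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. 757 (2019).
\bibitem[Fa]{Fa} A. Facchini, \emph{Direct sum decompositions of modules, semilocal endomorphism rings, and Krull monoids}, J. Algebra 256 (2002).
\bibitem[GK]{GK} L. Ge and R. Kadison, \emph{On tensor products of von Neumann algebras}, Invent. Math. 123 (1996).
\bibitem[GHW]{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).
\bibitem[HI]{HI} C. Houdayer and Y. Isono, \emph{Unique prime factorization and bicentralizer problem for a class of type $\mathrm{III}$ factors}, Adv. Math. 305 (2017).
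\bibitem[Is]{Is} Y. Isono, \emph{On fundamental groups of tensor product $\mathrm{II}_1$ factors}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[IM]{IM} Y. Isono and A. Marrakchi, \emph{Tensor product decompositions and rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[Oz1]{Oz1} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).
\bibitem[Oz2]{Oz2} N. Ozawa, \emph{Boundary amenability of relatively hyperbolic groups}, Topology Appl. 153 (2006).
\bibitem[OP1]{OP1} N. Ozawa and S. Popa, \emph{Some prime factorization results for type $\mathrm{II}_1$ factors}, Invent. Math. 156 (2004).
\bibitem[OP2]{OP2} N. Ozawa and S. Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).
\bibitem[Pe]{Pe} J. Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. 175 (2009).
\bibitem[Po]{Po} S. Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).
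\bibitem[PV]{PV} S. Popa and S. Vaes, \emph{Group measure space decomposition of $\mathrm{II}_1$ factors and W$^*$-superrigidity}, Invent. Math. 182 (2010).
\bibitem[T]{square} \emph{Property (T) groups with arbitrarily long direct product decompositions}, preprint, arXiv:2612.06551.
\bibitem[TD]{TD} R. Tucker-Drob, \emph{Invariant means and the structure of inner amenable groups}, Duke Math. J. 169 (2020).
\bibitem[Va]{Va} S. Vaes, \emph{Explicit computations of all finite index bimodules for a family of $\mathrm{II}_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[Zi]{Zi} R. Zimmer, \emph{Ergodic actions of semisimple groups and product relations}, Ann. of Math. 118 (1983).
\end{thebibliography}
\end{document}
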